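\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\numberwithin{equation}{section}

\newcommand\R{\mathbb R}
\newcommand\e{\varepsilon}
\newcommand\cE{\mathcal E}
\newcommand\cD{\mathcal D}
\newcommand\cW{\mathcal W}
\DeclareMathOperator{\dv}{div}

\allowdisplaybreaks

\begin{document}

\title[Singular minimizers in dimension seven]{Singular minimizers of the Alt-Phillips functional \\ in dimension seven}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Alt-Phillips functional
\begin{equation*}
\int \frac{|\nabla u|^2}2+u^\gamma\chi_{\{u>0\}}
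\end{equation*}
has a singular minimizing cone in~$\R^7$ for every~$\gamma\in(0,1)$.
For~$\gamma<2/5$, singular minimizers were known only in dimension at least~$2+2/\gamma$.

Using the recent classification of Bernoulli cones, we also show that seven is exactly the critical dimension for all small~$\gamma>0$.

The proof combines a first integral for the angular profile, a shooting argument and two explicit subcalibrations. No computer assistance is needed.
\end{abstract}

\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A basic family of free boundary problems, which goes back to~\cite{AP}, arises from minimizing the energy
\begin{equation}\label{J}
J_\gamma(u,D):=\int_D \frac{|\nabla u|^2}{2}+u^\gamma\chi_{\{u>0\}}
\end{equation}
among nonnegative functions. Minimizers solve~$\Delta u=\gamma u^{\gamma-1}$ in~$\{u>0\}$, and their natural degree of homogeneity is
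$$ a:=\frac2{2-\gamma}.$$

A nonnegative~$u\in H^1_{\rm loc}(\R^n)$ is a \emph{global minimizer} if it minimizes~$J_\gamma$ in every ball with respect to its own boundary values. A nontrivial global minimizer which is positively homogeneous of degree~$a$ is a \emph{minimizing cone}. Such a cone is \emph{flat} if it equals~$2^{a/2}a^{-a}(x\cdot e)_+^a$ for a unit vector~$e$, and \emph{singular} otherwise. The regularity of free boundaries is governed by the critical dimension\footnote{In~\cite{SY} the same name is used for the number~$d^*(\gamma)-1$.}
$$ d^*(\gamma):=\inf\big\{n:\ J_\gamma \mbox{ has a singular minimizing cone in }\R^n\big\}.$$
Indeed, free boundaries of minimizers are smooth when~$n<d^*(\gamma)$, and otherwise their singular set has Hausdorff dimension at most~$n-d^*(\gamma)$, see~\cite{AP,W,DS1,FY,CT1}.

When~$\gamma\in[1,2)$ the functional is convex, and singular cones exist already on the line.

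When~$\gamma=0$ one recovers the Bernoulli problem of~\cite{AC}. De Silva and Jerison~\cite{DJ} proved, with a computer-assisted step, that an axially symmetric cone in~$\R^7$ is minimizing (further examples are in~\cite{FTW}). Singular cones were ruled out in dimension three in~\cite{CJK}, in dimension four in~\cite{JS}, and in dimensions five and six in the recent preprint~\cite{O}, see also the survey~\cite{F2}. Thus~$d^*(0)=7$.

Much less is known when~$\gamma\in(0,1)$. One has~$d^*(\gamma)\ge3$ by~\cite{AP}, and~$d^*(\gamma)\ge4$ for~$\gamma\le2/3$ by a result of Fern\'andez-Real~\cite{F1}. Stable axially symmetric cones in low dimensions are studied in~\cite{KS}. In the other direction, Savin and Yu~\cite{SY} pointed out that no upper bound on~$d^*(\gamma)$ was available for any~$\gamma\in(0,1)$, and constructed singular minimizing cones, both radial and axially symmetric, for~$\gamma$ close to~$1$. Carducci and Tortone~\cite{CT2} then determined exactly when the radial cone~$C|x|^a$ is minimizing. In particular, they proved that
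\begin{equation}\label{RAD}
\mbox{for $n\ge5$, the radial cone in~$\R^n$ is minimizing if and only if }\gamma\ge\frac2{n-2}.
\end{equation}
To our knowledge, this is the best available information for small exponents. It gives~$d^*(\gamma)\le7$ for~$\gamma\ge2/5$, but for~$\gamma<2/5$ it only gives~$d^*(\gamma)\le\lceil 2+2/\gamma\rceil$, which diverges as~$\gamma\searrow0$.

The purpose of this paper is to prove the bound~$d^*(\gamma)\le7$ for all~$\gamma\in(0,1)$. By~\eqref{RAD}, this requires new cones, and they are provided by the following result.

\begin{theorem}\label{TH1}
Let~$\gamma\in(0,2/5]$. Then there exist~$t_0\in(0,1]$ and a minimizing cone~$u$ for~$J_\gamma$ in~$\R^7=\{(x',z):\ x'\in\R^6,\ z\in\R\}$, depending only on~$|x'|$ and~$|z|$, such that
$$ \{u>0\}=\big\{|z|<t_0|x'|\big\}.$$
\end{theorem}

Unlike the radial cone, these minimizers vanish on a set with nonempty interior, and their free boundary is a hypersurface with an isolated singularity. The consequence for the critical dimension is as follows.

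\begin{theorem}\label{TH2}
The following statements hold true.\smallskip

\noindent{\bf[i]} For every~$\gamma\in(0,1)$ we have~$d^*(\gamma)\le7$.\smallskip

\noindent{\bf[ii]} There exists~$\gamma_0>0$ such that~$d^*(\gamma)=7$ for every~$\gamma\in(0,\gamma_0)$.
\end{theorem}

By adding dummy variables, for all~$\gamma\in(0,1)$ and~$n\ge7$ we obtain a minimizer in~$\R^n$ whose singular set has dimension~$n-7$. For~$\gamma<\gamma_0$ this is the largest possible dimension, and free boundaries are smooth when~$n\le6$. Table~\ref{TAB} compares these results with the earlier ones.

\begin{table}[h]
\begin{tabular}{|l|l|l|}
\hline
Range of~$\gamma$ & From~\cite{AP,F1,CT2} & This paper\\
\hline\hline
$0<\gamma<\gamma_0$ & $4\le d^*\le\lceil2+2/\gamma\rceil$ & $d^*=7$\\
\hline
$0<\gamma<2/5$ & $4\le d^*\le\lceil2+2/\gamma\rceil$ & $d^*\le7$\\
\hline
$2/5\le\gamma<1$ & $3\le d^*\le\max\{5,\lceil2+2/\gamma\rceil\}$, with~$d^*=3$ near~$1$ & unchanged\\
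\hline
\end{tabular}\medskip
\caption{\footnotesize\sl Bounds on the critical dimension.}\label{TAB}
\end{table}

The proofs of Theorem~\ref{TH1} and of part~[i] of Theorem~\ref{TH2} are self-contained. Part~[ii] also uses the standard regularity theory and the theorem of the preprint~\cite{O}, both stated in Section~\ref{SMALL}. The number~$\gamma_0$ comes from a compactness argument and is not explicit, and we do not determine~$d^*(\gamma)$ for intermediate exponents.

Our starting point is the method by which Dipierro, Karakhanyan and Valdinoci~\cite{DKV} classified homogeneous solutions in the plane: pass to the power~$u^{1/a}$, and replace the singular angular equation with a first integral. We adapt it to dimension seven, where it gives quantitative control of a profile that is no longer explicit.

Here is the plan of the paper. Section~\ref{HEU} describes the strategy informally. In Section~\ref{RED} we reduce the equation to a first order system, which is solved in Section~\ref{SPE}. Section~\ref{SUP} provides supersolutions of the linearized equation, and Section~\ref{CAL} turns them into subcalibrations. Section~\ref{SMALL} deals with dimensions~$n\le6$, and the theorems are proved in Section~\ref{PRO}. In Section~\ref{COM} we recover the case of~\eqref{RAD} that we use.

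\section{A heuristic overview}\label{HEU}

Set~$s:=2(a-1)$ and~$w:=\frac a{\sqrt2}u^{1/a}$, so that~$w=r\,y(\theta)$ for a homogeneous solution depending on one angle. In the plane, the first integral of~\cite{DKV} says that
$$ y^s\big(1-y^2-(y')^2\big)$$
is constant. The natural free boundary condition~$|\nabla w|=1$ forces this constant to vanish, and only the flat solution survives.

For axially symmetric solutions in~$\R^7$, with~$\theta$ the latitude, one finds instead
$$ \Big(y^s\big(1-y^2-(y')^2\big)\Big)'=10\,y^s\,y'\,(y-y'\tan\theta).$$
The quantity on the left must still vanish at the free boundary. Integrating from there determines its leading term, of order~$y^{1+s}$. We take as a new unknown a normalized version~$b$ of the remainder, of order~$y^{2+s}$. The free boundary condition then reduces to the boundedness of~$b$, and a bounded solution can be found by shooting between two explicit barriers.

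To prove minimality we use two supersolutions of the linearized equation, with the same angular part and with degrees~$-3.22$ and~$-3$. The first one, say~$\varphi$, makes all the functions~$(w-\lambda\varphi)_+$, with~$\lambda>0$, subsolutions. This is the form of the lower barrier in~\cite{DJ}. The second one is used above the cone. There we do not construct a foliation, but we write down directly a vector field whose divergence has a sign.

As~$\gamma\searrow0$ there is very little room in the choice of~$\varphi$, which explains the specific constants below. All decimal numbers in the paper are exact.

\section{Reduction to a system of ODEs}\label{RED}

Given~$\gamma\in(0,1)$ and~$u\ge0$, we always use the notation
\begin{equation}\label{W}
s:=\frac{2\gamma}{2-\gamma}=2(a-1),\qquad w:=\frac a{\sqrt2}\,u^{\frac1a},\qquad \Omega:=\{w>0\}.
\end{equation}
As in~\cite{AP}, the energy~$J_\gamma(u,D)$ equals~$(\sqrt2/a)^s$ times
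$$ \cE_s(w,D):=\int_{D\cap\{w>0\}} w^s\big(1+|\nabla w|^2\big),$$
and the equation for~$u$ becomes
\begin{equation}\label{EQ}
w\,\Delta w=\frac s2\big(1-|\nabla w|^2\big)\qquad\mbox{in }\Omega.
\end{equation}
The range~$\gamma\in(0,2/5]$ corresponds to~$s\in(0,1/2]$, and we assume it in Sections~\ref{RED}, \ref{SPE} and~\ref{SUP}.

For~$x=(x',z)\in\R^6\times\R$ we write
$$ \rho:=|x'|,\qquad r:=|x|,\qquad t:=\frac z\rho=\tan\theta,\qquad Z:=\sin^2\theta=\frac{t^2}{1+t^2}.$$
We consider the following system for two functions~$\eta(t)$ and~$b(t)$:
\begin{equation}\label{SYS}
\eta'=\frac{c\,\omega}{1+t^2},\qquad \omega\, b'=(2+s)\,\eta\, b-\frac{(6+s)\,c\,t}{1+t^2},\qquad \eta(0)=0,
\end{equation}
where
\begin{equation}\label{DEFS}
\xi:=t\eta,\qquad \omega:=1-\xi,\qquad c:=\frac{5-s\,b\,\omega}{1+s}.
\end{equation}
The system is regular as long as~$\omega>0$. By uniqueness, $\eta$ is odd and~$b$ is even.

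\begin{lemma}\label{LRED}
Let~$(\eta,b)$ solve~\eqref{SYS} in~$(-t_0,t_0)$, with~$\omega>0$ and~$b(0)\ge0$. Set
$$ K:=c+b\,\omega=\frac{5+b\,\omega}{1+s}\qquad\mbox{and}\qquad
g(t):=\frac1{\sqrt{1+2K(0)}}\exp\left(\int_0^t\frac{c(\zeta)\,\zeta}{1+\zeta^2}\,d\zeta\right).$$
Then~$w:=\rho\,g(t)\,\omega(t)$ solves~\eqref{EQ} in~$\{|z|<t_0\rho\}$, and
\begin{equation}\label{GRAD}
w_\rho=g,\qquad w_z=-\eta g,\qquad 1-|\nabla w|^2=2K\omega g^2.
\end{equation}
\end{lemma}

\begin{proof}
Let~$\kappa:=c/(1+t^2)$ and~$f:=g\omega$. We have~$g'=t\kappa g$ and~$\omega'=-\eta-t\kappa\omega$, whence
$$ f'=-\eta g,\qquad f-tf'=g,\qquad f''=-\kappa g.$$
This gives the first two identities in~\eqref{GRAD}, and also
$$ \rho\,\Delta w=(1+t^2)f''+5g=(5-c)g=sKg.$$
Hence it remains to show that~$I:=g^2(1+\eta^2+2K\omega)$ is identically~$1$. We have~$I(0)=1$. Using~$t\eta+\omega=1$ and~$\kappa(t+\eta)=c\eta+t\kappa\omega$, we compute
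$$ \frac{I'}{2g^2}=\kappa(t+\eta)+t\kappa\omega K-\eta K+\omega K'=\omega\big(K'+t\kappa(K+1)-\eta b\big).$$
On the other hand, by~\eqref{SYS},
\begin{equation}\label{BOM}
(1+s)K'=(b\omega)'=(1+s)\eta b-t\kappa(6+s+b\omega)=(1+s)\big(\eta b-t\kappa(K+1)\big).
\end{equation}
Therefore~$I'=0$.
\end{proof}

\section{Two special functions $\eta(t)$ and $b(t)$}\label{SPE}

In this section we find a solution of~\eqref{SYS} for which~$b$ stays bounded until~$\omega$ vanishes. We set
$$ \tau:=\frac{3s}{1+s}\in(0,1],\qquad\mbox{so that}\qquad c=5-\frac\tau3\,(5+b\omega),$$
and we introduce the comparison functions
$$ \bar b(t):=3.4+0.6\,\tau+2t^2,\qquad \ell(Z):=3-5Z+Z^2,\qquad j(Z):=2+(1-\tau)\,\ell(Z).$$
Note that~$\ell$ is positive and decreasing in~$[0,0.6]$.

\begin{lemma}\label{APRI}
Let~$(\eta,b)$ solve~\eqref{SYS} in~$[0,T]$, with~$\omega>0$ and~$0\le b\le\bar b$. Then~$T<1$ and, in~$[0,T]$,
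\begin{equation}\label{XI}
c\ge5-3\tau\ge2\qquad\mbox{and}\qquad \frac\xi Z\ge j(Z)\ge2,
\end{equation}
where~$\xi/Z$ takes the value~$c(0)$ at~$t=0$.
\end{lemma}

\begin{proof}
Since~$b(0)\le4$, we have~$c(0)\ge5-3\tau=j(0)$. Consider the largest interval~$[0,T']\subseteq[0,T]\cap[0,1]$ in which~$\xi/Z\ge1$. In it,
$$ b\omega\le(4+2t^2)(1-Z)\le4,$$
so that~$c\ge c_0:=5-3\tau$. Thus, by~\eqref{SYS},
$$ t\xi'=\xi+cZ(1-\xi)\ge\xi+c_0Z(1-\xi).$$
Let~$\underline\xi:=Zj(Z)$, and note that~$t\frac d{dt}=2Z(1-Z)\frac d{dZ}$. The quantity
$$ t\underline\xi'-\underline\xi-c_0Z(1-\underline\xi)$$
is a quadratic polynomial in~$\tau$ with leading coefficient~$3Z^2\ell\ge0$. It equals~$-Z^4$ for~$\tau=0$ and~$0$ for~$\tau=1$, and so it is nonpositive. Consequently, $d:=(\xi-\underline\xi)/t$ satisfies~$d(0)=0$ and~$d'\ge-c_0t\,d/(1+t^2)$, which gives~$d\ge0$.

This proves~\eqref{XI} in~$[0,T']$. Since~$2Z\le\xi<1$, we get~$T'<1$, and then~$T'=T$ by maximality.
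\end{proof}

Next we check that~$\bar b$ can only be crossed upwards. Observe that~$b'/t$ extends continuously to~$t=0$, by~\eqref{SYS}.

\begin{lemma}\label{BARR}
In the setting of Lemma~\ref{APRI}, if~$b=\bar b$ at some point of~$[0,T]$, then~$(b-\bar b)'/t>0$ at that point.
\end{lemma}

\begin{proof}
Let~$C_0:=3.4-1.4Z$ and~$C:=(1-Z)\bar b=C_0+0.6\,\tau(1-Z)$. We have~$s\ge\tau/3$ and
$$ (6+s)c\le30-\frac{25}3\tau-2\tau b\omega.$$
Hence, at the given point,
\begin{align*}
H:=\frac{\omega\,(b-\bar b)'}t&=(2+s)\,C\,\frac\xi Z-(6+s)\,c\,(1-Z)-4\omega\\
&\ge\Big(2+\frac\tau3\Big)C\,\frac\xi Z-\Big(30-\frac{25}3\tau\Big)(1-Z)+(2\tau C-4)(1-\xi).
\end{align*}
As~$Z\le1/2$, the last expression is increasing in~$\xi/Z$, and so by~\eqref{XI}
$$ H\ge CM-\Big(30-\frac{25}3\tau\Big)(1-Z)-4+4Zj,\qquad\mbox{with}\quad M:=\Big(2+\frac\tau3-2\tau Z\Big)j+2\tau.$$
Let~$M_1:=\frac{20}3-4Z$. Since~$2+\frac\tau3-2\tau Z\ge\frac43$,
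$$ M-M_1=(1-\tau)\left[\Big(2+\frac\tau3-2\tau Z\Big)\ell-\frac83+4Z\right]\ge\frac43(1-\tau)(1-Z)^2\ge0.$$
Therefore
$$ H\ge \widehat H(\tau):=C_0M+0.6\,\tau(1-Z)M_1-\Big(30-\frac{25}3\tau\Big)(1-Z)-4+4Zj.$$
For fixed~$Z$, this is a quadratic polynomial in~$\tau$ with leading coefficient~$A:=C_0\,\ell\,(2Z-\frac13)$, and
$$ \widehat H(0)=2Z+0.8Z^2+1.2Z^3\ge0,\qquad \widehat H(1)=1+\frac Z3+8Z^2.$$
Using~$2Z^3\le Z^2$ we see that
$$ \ell\,\Big(2Z-\frac13\Big)-\frac53Z\le-\frac{28}3Z^2+6Z-1<0.$$
Thus~$A\le\frac{17}3Z<\widehat H(1)$, because~$8Z^2-\frac{16}3Z+1$ has no real roots. We conclude that
\begin{equation*}
\widehat H(\tau)=(1-\tau)\widehat H(0)+\tau\big(\widehat H(1)-(1-\tau)A\big)>0.\qedhere
\end{equation*}
\end{proof}

We can now run a shooting argument of Wa\.zewski type.

\begin{prop}\label{EXI}
There exist~$t_0\in(0,1]$ and a solution of~\eqref{SYS} in~$(-t_0,t_0)$ such that~$\omega>0$, $0\le b\le\bar b$, and~$\omega(t)\to0$ as~$t\nearrow t_0$. The functions~$\eta$, $c$, $g$ and~$g'$ are Lipschitz continuous in~$[-t_0,t_0]$, and~$g\ge g(0)>0$.
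\end{prop}

\begin{proof}
For~$b_0\in[0,\bar b(0)]$, take the solution with~$b(0)=b_0$ and follow it for~$t\ge0$ as long as~$\omega>0$ and~$0\le b\le\bar b$. By Lemma~\ref{APRI}, this stops at some~$T\in[0,1]$. Since~$\eta'$ is bounded, $\omega$ has a limit at~$T$.

Suppose that this limit is positive for every~$b_0$. Then each solution continues past~$T$, and either~$b(T)=0$ or~$b(T)=\bar b(T)$. At any point where~$b=0$ we have~$b'/t<0$, by~\eqref{SYS}. At any point of~$[0,T]$ where~$b=\bar b$ we have~$(b-\bar b)'/t>0$, by Lemma~\ref{BARR}. So~$T$ is the first contact time and the crossing is strict. As~$b$ and~$b'/t$ depend continuously on~$(t,b_0)$, also at~$t=0$, the two alternatives define disjoint relatively open subsets of~$[0,\bar b(0)]$. The first contains~$0$ and the second contains~$\bar b(0)$, which contradicts connectedness.

Hence the limit vanishes for some~$b_0$, and we take~$t_0:=T$. By~\eqref{BOM}, the derivative of~$b\omega$ is bounded, and the remaining claims follow.
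\end{proof}

From now on~$(\eta,b)$ is this solution, and~$w$ is the function of Lemma~\ref{LRED}, extended by zero outside~$\Omega=\{|z|<t_0\rho\}$. It is Lipschitz continuous and homogeneous of degree one, and~$Z<1/2$ in~$\Omega$. We need a sharper bound on the opening of~$\Omega$. Let
\begin{equation}\label{PAR}
\delta:=\frac{3s}2\in\Big(0,\frac34\Big],\qquad \alpha:=0.365+\delta,\qquad\beta:=1.35+\delta,\qquad Z_1:=\frac\alpha\beta\in(0.27,\,0.54).
\end{equation}

\begin{lemma}\label{OPEN}
In~$\Omega$ we have~$Z<Z_1$ and~$\xi\ge Z/Z_1$.
\end{lemma}

\begin{proof}
It suffices to check that
\begin{equation}\label{Z1}
Z_1\,j(Z_1)\ge1.
\end{equation}
Indeed, \eqref{XI} then gives~$\xi\ge Zj(Z_1)\ge Z/Z_1$ as long as~$Z\le Z_1$, and the value~$Z_1$ is not reached because~$\xi<1$.

If~$Z_1\ge1/2$, then~\eqref{Z1} is clear. Otherwise, let~$q:=1-2Z_1\in(0,0.46)$, so that~\eqref{Z1} reads~$(1-\tau)Z_1\ell(Z_1)\ge q$. Solving~\eqref{PAR} for~$s$, we find
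$$ 1-\tau=\frac{1-2s}{1+s}=\frac{4.46-8.4Z_1}{2.27-0.3Z_1}\ge\frac{4.2\,q+0.26}{2.19}.$$
The function~$Z\ell(Z)$ is concave in~$[0,1]$. It exceeds~$0.465$ at~$0.27$, and it equals~$0.464$ at~$0.4$ and~$0.375$ at~$0.5$. If~$q\ge0.2$, then~$Z_1\ell(Z_1)\ge0.464$, and
$$ 0.464\,(4.2\,q+0.26)-2.19\,q=0.12064-0.2412\,q>0.$$
If~$q\le0.2$, then~$Z_1\ell(Z_1)\ge0.375+0.4\,q$, and
\begin{equation*}
(0.375+0.4\,q)(4.2\,q+0.26)-2.19\,q=0.0975-0.511\,q+1.68\,q^2>0.\qedhere
\end{equation*}
\end{proof}

\section{The supersolutions $\varphi_\nu$ of the linearized equation}\label{SUP}

The linearization of~\eqref{EQ} at~$w$ is the operator
$$ L\varphi:=\Delta\varphi+s\,\frac{\nabla w\cdot\nabla\varphi}w+\frac{\Delta w}w\,\varphi.$$
As is usual for axially symmetric solutions (see e.g.~\cite{KS}), we differentiate the equation with respect to~$\rho$. Since~$w_\rho=g$, this gives~$Lg=5g/\rho^2$. Hence, with the weight~$m:=w^sg^2$, for every function~$\psi$ we have
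\begin{equation}\label{LG}
\frac{L(g\psi)}g=\frac{\dv(m\nabla\psi)}m+\frac{5\psi}{\rho^2}.
\end{equation}
We define
$$ Y(Z):=\frac{\alpha-\beta Z}{1+Z},\qquad \psi_\nu:=r^{-\nu}\exp\left(\int_0^Z\frac{Y(\zeta)}{1-\zeta}\,d\zeta\right),\qquad \varphi_\nu:=g\,\psi_\nu.$$
By Lemma~\ref{OPEN}, $\xi/\omega\ge Z/(Z_1-Z)$, and so in~$\Omega$
\begin{equation}\label{YB}
0\le Y\le\frac32\qquad\mbox{and}\qquad \frac{Y\xi}\omega\ge\frac{\beta Z}{1+Z}\ge\frac{1.35\,Z}{1+Z}.
\end{equation}
We also record the angular derivatives
\begin{equation}\label{ANG}
\partial_\theta\log\psi_\nu=2tY,\qquad \partial_\theta\log g=ct,\qquad \partial_\theta\log w=-t-\frac{(1+t^2)\,\eta}\omega.
\end{equation}

\begin{prop}\label{SUPER}
If~$\nu\in\{3,\,3.22\}$, then~$L\varphi_\nu\le0$ in~$\Omega$.
\end{prop}

\begin{proof}
On functions of~$\theta$, the spherical Laplacian is~$\partial_\theta^2-5t\,\partial_\theta$. Thus, \eqref{LG} and~\eqref{ANG} give
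\begin{align*}
\frac{\rho^2L\varphi_\nu}{\varphi_\nu}&=5-\nu(5+s-\nu)(1-Z)+4Z(1-Z)\frac{dY}{dZ}+4ZY^2\\
&\qquad+\big(2+(4c-10-2s)Z\big)Y-\frac{2sY\xi}\omega.
\end{align*}
For both values of~$\nu$ we have~$\nu(5+s-\nu)\ge5.73+3s=5+2\alpha$. Also, $c\le5/(1+s)\le5-\frac{10}3s$, so that~$4c-10-2s\le10-10\delta$. Using also~\eqref{YB}, we obtain
\begin{align*}
(1+Z)^2\,\frac{\rho^2L\varphi_\nu}{\varphi_\nu}&\le\big(5-(5+2\alpha)(1-Z)\big)(1+Z)^2-4(\alpha+\beta)Z(1-Z)+4Z(\alpha-\beta Z)^2\\
&\qquad+\big(2+10(1-\delta)Z\big)(\alpha-\beta Z)(1+Z)-1.8\,\delta Z(1+Z)\\
&=Z\,\big(G_0+\delta G_1+\delta^2G_2\big),
\end{align*}
where
\begin{align*}
G_0&:=-0.3771+1.098Z-0.48Z^2,\\
G_1&:=-2.53+2.33Z+16.3Z^2,\\
G_2&:=-6-8Z+14Z^2.
\end{align*}
Note that~$G_2\le-6$, since~$Z\le1/2$. If~$Z\le0.3$, then~$G_0$ and~$G_1$ are negative too, and we are done.

Let now~$Z\in[0.3,0.5]$. The condition~$Z\le Z_1$ means that~$(\delta+1.35)(1-Z)\ge0.985$. Since~$(2.7Z+0.55)(1-Z)<0.98$ for all~$Z$, it follows that~$\delta\ge2.7Z-0.8$. Hence
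$$ G_1+\delta G_2\le2.27-13.87Z+16.3Z^2\le-0.4,$$
where the last inequality needs to be checked only at~$Z=0.3$ and~$Z=0.5$, by convexity. As a result,
\begin{equation*}
G_0+\delta G_1+\delta^2G_2\le G_0-0.4\,(2.7Z-0.8)=-0.0571+0.018Z-0.48Z^2<0.\qedhere
\end{equation*}
\end{proof}

The faster decaying supersolution also satisfies a nonlinear inequality.

\begin{prop}\label{EIK}
If~$\nu=3.22$, then~$|\nabla w-w\nabla\log\varphi_\nu|\ge1$ in~$\Omega$.
\end{prop}

\begin{proof}
Let~$\tilde c:=c+2Y\ge c>0$. By~\eqref{GRAD} and~\eqref{ANG},
$$ P:=\frac{|\nabla w-w\nabla\log\varphi_\nu|^2-1}{\omega^2g^2}=(\nu^2+2\nu)(1-Z)+\tilde c^{\,2}Z+2\tilde c\Big(Z+\frac\xi\omega\Big)-\frac{2c}\omega-2b.$$
We have~$\nu^2+2\nu\ge16.8$ and~$\tilde c^{\,2}\ge c^2\ge6c-9$. Moreover, $4Y\xi/\omega\ge3.6Z$ by~\eqref{YB}, and~$2b\le6.8+1.2\tau+8Z$ because~$t^2\le2Z$. Therefore
\begin{align*}
P&\ge16.8(1-Z)+(6c-9)Z-2c(1-Z)+3.6Z-6.8-1.2\tau-8Z\\
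&=10-1.2\tau-30.2Z+(8Z-2)\,c.
\end{align*}
If~$Z\le1/4$, we use~$c\le5-\frac53\tau$ and get
$$ P\ge\frac{32}{15}\tau+9.8Z-\frac{40}3\tau Z.$$
The right hand side is affine in~$Z$, and it is positive at~$Z=0$ and at~$Z=1/4$.

If~$Z\ge1/4$, we use~$b\le6$ and~$\omega\le1-2Z$, which give~$c\ge\frac43+4Z$. Then
$$ P\ge6.1-27.6Z+32Z^2,$$
and this polynomial has no real roots.
\end{proof}

\section{Calibration methods}\label{CAL}

We now pass from these differential inequalities to minimality. We use subcalibrations, in the spirit of the proof in~\cite{DP} for the Simons cone. A one-dimensional calibration was used for the radial cone in~\cite{CT2}.

In Lemmas~\ref{SIDES}, \ref{CRIT} and~\ref{BELOW}, the exponent~$\gamma\in(0,1)$ is arbitrary, $w\ge0$ is any Lipschitz continuous solution of~\eqref{EQ} in~$\R^7$, and~$u$ is related to it by~\eqref{W}. We call \emph{competitor} a locally Lipschitz function~$\tilde u\ge0$ which agrees with~$u$ outside a compact subset of~$B_R\setminus\{0\}$, for some~$R$. We say that~$u$ is \emph{minimizing from above} if~$J_\gamma(u,B_R)\le J_\gamma(\tilde u,B_R)$ for all competitors~$\tilde u\ge u$, and \emph{minimizing from below} if the same holds for all competitors~$\tilde u\le u$.

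\begin{lemma}\label{SIDES}
If~$u$ is minimizing from above and from below, then it is a global minimizer.
\end{lemma}

\begin{proof}
The identity
$$ J_\gamma(\max\{u,\tilde u\},B_R)+J_\gamma(\min\{u,\tilde u\},B_R)=J_\gamma(u,B_R)+J_\gamma(\tilde u,B_R)$$
gives~$J_\gamma(u,B_R)\le J_\gamma((u+\zeta)_+,B_R)$ for all~$\zeta\in C^\infty_c(B_R\setminus\{0\})$. These functions~$\zeta$ are dense in~$H^1_0(B_R)$, and the right hand side is continuous in~$\zeta\in H^1_0(B_R)$ because~$\gamma>0$.
\end{proof}

Consider the regions above and below the graph of~$w$, namely
$$ \cW^+:=\big\{(x,W):\ x\ne0,\ W\ge w(x)\big\},\qquad \cW^-:=\big\{(x,W):\ x\in\overline\Omega\setminus\{0\},\ 0\le W\le w(x)\big\}.$$
For a map~$(p,Q)$ with values in~$\R^7\times\R$ we write
$$ \cD:=\dv_x(2W^sp)+\partial_W(W^sQ).$$

\begin{lemma}\label{CRIT}
Let~$(p,Q)$ be locally Lipschitz in~$\cW^+$ (respectively, in~$\cW^-$). Assume that
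\begin{itemize}
\item[(a)] $Q\ge|p|^2-1$,
\item[(b)] $p=\nabla w$ and~$Q=|\nabla w|^2-1$ at the points~$(x,w(x))$ with~$x\in\Omega$,
\item[(c)] $\cD\le0$ (respectively, $\cD\ge0$) almost everywhere.
\end{itemize}
Then~$u$ is minimizing from above (respectively, from below).
\end{lemma}

\begin{proof}
Let~$\tilde u$ be a competitor on the appropriate side, and let~$v:=\frac a{\sqrt2}\tilde u^{1/a}$. Since~$1+s\ge a$, the function~$v^{1+s}$ is locally Lipschitz. We understand~$v^s\nabla v$ as~$\nabla v^{1+s}/(1+s)$, which vanishes almost everywhere in~$\{v=0\}$. By~(a),
$$ v^s\big(1+|\nabla v|^2\big)\chi_{\{v>0\}}\ge2v^s\nabla v\cdot p(x,v)-v^sQ(x,v)$$
almost everywhere, and by~(b) equality holds when~$v$ is replaced by~$w$.

The vector field~$x\mapsto\int_{w(x)}^{v(x)}2W^sp(x,W)\,dW$ is Lipschitz continuous and compactly supported, so its divergence has zero integral. That is,
$$ \int_{B_R}\Big(2v^s\nabla v\cdot p(x,v)-2w^s\nabla w\cdot p(x,w)\Big)\,dx=-\int_{B_R}\int_{w(x)}^{v(x)}\dv_x(2W^sp)\,dW\,dx.$$
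To justify the chain rule, one can extend~$p$ in a Lipschitz way from the relevant compact set, mollify it, and pass to the limit. Since~$s>0$, the function~$W^sQ$ is absolutely continuous in~$W$ up to~$W=0$. Altogether,
$$ \cE_s(v,B_R)-\cE_s(w,B_R)\ge-\int_{B_R}\int_{w(x)}^{v(x)}\cD\,dW\,dx,$$
which is nonnegative in both cases, by~(c).
\end{proof}

The next result extends to positive exponents the condition used in~\cite{DJ} for the lower barrier.

\begin{lemma}\label{BELOW}
Let~$\varphi>0$ be smooth in~$\Omega$, with~$\nabla w$ and~$\nabla\log\varphi$ locally Lipschitz in~$\overline\Omega\setminus\{0\}$. If~$L\varphi\le0$ and~$|\nabla w-w\nabla\log\varphi|\ge1$ in~$\Omega$, then~$u$ is minimizing from below.
\end{lemma}

\begin{proof}
In~$\cW^-$ we set~$d:=w-W\ge0$, $p:=\nabla w-d\,\nabla\log\varphi$ and~$Q:=|p|^2-1$. Conditions~(a) and~(b) are clear. Moreover,
$$ \frac{\cD}{2W^{s-1}}=W\Big(\Delta w-d\,\frac{\Delta\varphi}\varphi\Big)+\frac s2\big(|p|^2-1\big).$$
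Expressing~$\Delta\varphi$ through~$L\varphi$ and using~\eqref{EQ}, we rewrite this as
\begin{equation*}
\frac{\cD}{2W^{s-1}}=-W\,d\,\frac{L\varphi}\varphi+\frac{s\,d^2}{2w^2}\Big(|\nabla w-w\nabla\log\varphi|^2-1\Big)\ge0.\qedhere
\end{equation*}
\end{proof}

For the upper side we need an elementary inequality for the polynomial
$$ N(E,\vartheta,\Sigma):=1-\Big(\frac56+\frac\vartheta2\Big)E-\frac{5+9\Sigma-30\vartheta}{72}\,E^2.$$

\begin{lemma}\label{POLY}
Let~$\vartheta,\Sigma\in[1/2,1]$. Then~$N(1,\vartheta,\Sigma)\le-1/144$ and, for all~$E\in[0,1]$,
\begin{equation}\label{NR}
N\le(1-E)^{\frac56}\,S,\qquad\mbox{where}\quad S:=\sqrt{\Big(1-\frac{\vartheta E}2\Big)^2-\frac{\Sigma E^2}4}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from~$72\,N(1,\vartheta,\Sigma)=7-9\Sigma-6\vartheta$. Let now~$E<1$. We have~$S^2\ge1-E$, and so
$$ \partial_\Sigma\Big((1-E)^{\frac56}S-N\Big)=\frac{E^2}8\left(1-\frac{(1-E)^{5/6}}S\right)\ge0.$$
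Thus we may take~$\Sigma=1/2$. Since~$S$ is concave and~$N$ is affine in~$\vartheta$, we may also take~$\vartheta\in\{1/2,1\}$. Furthermore,
$$ (3-2E)^3-(1-E)(3-E)^3=E^3(2-E)\ge0,$$
that is, $(1-E)^{-1/3}\ge(3-E)/(3-2E)$. Hence it suffices to show that
\begin{equation}\label{NR2}
(3-2E)\,N^2\le(1-E)^2(3-E)\,S^2\qquad\mbox{whenever }N\ge0.
\end{equation}

If~$\vartheta=1/2$, then
$$ N=(1-E)\Big(1-\frac E{12}\Big)-\frac{E^2}{144}\le(1-E)\Big(1-\frac E{12}-\frac{E^2}{144}\Big),$$
and~\eqref{NR2} follows from
\begin{align*}
(3-2E)\Big(1-\frac E{12}-\frac{E^2}{144}\Big)^2&\le(3-2E)\Big(1-\frac E6-\frac{E^2}{144}+\frac{E^3}{576}\Big)\\
&\le3-\frac52E+\frac5{16}E^2+\frac1{16}E^3=(3-E)\,S^2.
\end{align*}

If~$\vartheta=1$, then~$N=1-\frac43E+\frac{41}{144}E^2$, which is negative for~$E\in[0.95,1]$. Also,
$$ (1-E)^2(3-E)\,S^2-(3-2E)\,N^2=E^3\Big(\frac7{72}-\frac{35}{256}E+\frac{385}{10368}E^2\Big).$$
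The last factor is decreasing in~$[0,1]$ and positive at~$E=0.95$, which gives~\eqref{NR2}.
\end{proof}

\begin{prop}\label{ABOVE}
Let~$s\in(0,1/2]$, and let~$w$ be the cone constructed in Section~\ref{SPE}. Then~$u$ is minimizing from above.
\end{prop}

\begin{proof}
We regard~$w$ as a function of two variables, $w=w(\rho,z)$. Since~$w_\rho=g\ge g(0)>0$ in~$\Omega$, for each~$(x,W)\in\cW^+$ there is a unique~$h\ge|z|/t_0$ such that
$$ w(h,z)=W.$$
We have~$h\ge\rho$ and~$h>0$, and~$h$ is a Lipschitz function of~$(z,W)$, with~$h_W=1/g$ and~$h_z=\eta$. We use~$(\rho,z,h)$ as coordinates. \emph{For the rest of this proof, the functions~$w$, $g$, $\eta$, $m$, $Z$, $Y$ and~$\psi_3$ are evaluated at~$(h,z)$ in place of~$(\rho,z)$}, and~$\nabla_*$ and~$\dv_*$ denote the gradient and the divergence in the plane of~$(h,z)$.

Let
$$ V=(V_1,V_2):=-\frac h3\,\nabla_*\log\psi_3.$$
By~\eqref{ANG},
$$ V_1=1-Z+\frac23ZY\qquad\mbox{and}\qquad |V|^2=1-Z+\frac49ZY^2.$$
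Both quantities lie in~$[1/2,1]$, thanks to~\eqref{YB}. By~\eqref{LG} and Proposition~\ref{SUPER},
$$ \frac{\dv_*(h^5m\nabla_*\psi_3)}{h^5m}+\frac{5\psi_3}{h^2}\le0,$$
which in terms of~$V$ reads
\begin{equation}\label{RIC}
\frac{3h}m\dv_*(mV)\ge5+9|V|^2-12V_1.
\end{equation}
The right hand side is at least~$1+(3V_1-2)^2>0$.

Now we set
$$ \mu:=\frac\rho h\in[0,1],\qquad E:=1-\mu^6,\qquad \Pi:=\frac{N_+(E,V_1,|V|^2)}{\mu^5},$$
where~$N_+$ is the positive part of~$N$, and we define
$$ p:=g\,\Big(\Pi\,\frac{x'}\rho,\ -\eta-\frac{EV_2}2\Big),\qquad Q:=g^2\big(1+\eta^2-EV_1+E\eta V_2\big)-1.$$
By the first claim in Lemma~\ref{POLY}, $\Pi$ vanishes for small~$\mu$. Hence~$(p,Q)$ is locally Lipschitz in~$\cW^+$, including along the axis~$\{\rho=0\}$. Let us verify the conditions of Lemma~\ref{CRIT}.

On the graph of~$w$ over~$\Omega$ we have~$E=0$ and~$\Pi=1$, and~(b) follows from~\eqref{GRAD}. Also,
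$$ Q+1-|p|^2=g^2\left(\Big(1-\frac{EV_1}2\Big)^2-\frac{E^2|V|^2}4-\Pi^2\right),$$
which is nonnegative by~\eqref{NR}. This is~(a).

It remains to prove~(c). In the new coordinates, $\partial_W$ becomes~$g^{-1}\partial_h$, and the derivative in~$z$ at fixed~$W$ becomes~$\partial_z+\eta\,\partial_h$. Since~$\partial_zg+\partial_h(\eta g)=0$, denoting by~$p_7$ the last component of~$p$ we obtain
\begin{align*}
g\,\cD&=\frac{2m}{\rho^5}\,\partial_\rho(\rho^5\Pi)+\partial_z\big(2w^sg\,p_7\big)+\partial_h\big(w^s(Q+2\eta g\,p_7)\big)\\
&=\frac{2m}{\rho^5}\,\partial_\rho(\rho^5\Pi)+\Big[\partial_z\big(2w^sw_hw_z\big)+\partial_h\big(w^s(w_h^2-w_z^2-1)\big)\Big]-\dv_*(mEV).
\end{align*}
By~\eqref{EQ}, the term in square brackets equals
$$ 2w^sw_h(w_{hh}+w_{zz})+s\,w^{s-1}w_h\big(w_h^2+w_z^2-1\big)=-\frac{10\,m}h.$$
Moreover, $h\rho^{-5}\partial_\rho(\rho^5\Pi)=-6\,\partial_EN_+$ and~$h\,\partial_hE=6(1-E)$. Thus, by~\eqref{RIC}, almost everywhere
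$$ \frac{hg}m\,\cD\le-12\,\partial_EN_+-\Big[10+6(1-E)V_1+\frac E3\big(5+9|V|^2-12V_1\big)\Big].$$
The last bracket is positive, and it coincides with~$-12\,\partial_EN$ by the definition of~$N$. So the right hand side vanishes where~$N>0$ and is negative where~$N<0$, while~$\{N=0\}$ has measure zero. This gives~(c).
\end{proof}

\section{Behavior of minimizing cones near $\gamma=0$}\label{SMALL}

Here we exclude singular cones in low dimensions for small positive exponents. A result of this kind for~$\gamma\nearrow0$ is in~\cite{DS2}. We rely on the following two facts.\smallskip

\noindent{\bf[R]} \emph{Let~$\gamma\in(0,1)$ and~$n=d^*(\gamma)$. Then~$n\ge3$ and, for every minimizing cone in~$\R^n$, the set~$\Omega$ is of class~$C^1$ away from the origin, $w\in C^1(\overline\Omega\setminus\{0\})$, and~$|\nabla w|=1$ on~$\partial\Omega\setminus\{0\}$.} This is dimension reduction together with the regularity of flat free boundaries, see~\cite{AP,W,DS1,FY,CT1}.\smallskip

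\noindent{\bf[B]} \emph{If~$n\le6$, every nonzero, nonnegative global minimizer of~$\cE_0$ in~$\R^n$ which is homogeneous of degree one has the form~$(x\cdot e)_+$, with~$|e|=1$.} This is proved in~\cite{CJK,JS} for~$n\le4$ and in~\cite{O} for~$n=5,6$, see also~\cite{F2}.

\begin{prop}\label{LOW}
There exists~$\gamma_0>0$ such that~$d^*(\gamma)\ge7$ for all~$\gamma\in(0,\gamma_0)$.
\end{prop}

\begin{proof}
Suppose not. Then there are~$n\le6$ and~$\gamma_k\searrow0$ with~$d^*(\gamma_k)=n$. Take singular minimizing cones in~$\R^n$ for these exponents, and let~$s_k\le1$, $w_k$ and~$\Omega_k$ be as in~\eqref{W}.\smallskip

\emph{Step 1: uniform bounds.} For a solution of~\eqref{EQ}, the function~$P:=|\nabla w|^2$ satisfies
$$ \Delta P+s\,\frac{\nabla w\cdot\nabla P}w=2|D^2w|^2+s\,\frac{P(P-1)}{w^2},$$
so it has no interior maximum larger than~$1$ (compare~\cite{F1}). By~[R] and homogeneity, $|\nabla w_k|\le1$. In particular, $\Delta w_k\ge0$ in~$\Omega_k$.

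We claim that, for some~$\lambda>0$ depending only on~$n$,
\begin{equation}\label{ND}
\sup_{B_R(x)}w_k>\lambda R\qquad\mbox{for all $x\in\Omega_k$ and~$R>0$.}
\end{equation}
To see this, let~$w$ be a minimizer of~$\cE_s$ in~$B_1$, with~$s\in(0,1]$, $|\nabla w|\le1$ and~$w\le\lambda\le1/4$. Set~$F(R):=\cE_s(w,B_R)$. Comparing~$w$ with~$\min\{w,(|x|-R+\lambda)_+\}$ we get~$F(R)\le2(F(R)-F(R-\lambda))$, that is, $F(R-\lambda)\le F(R)/2$. Together with the gradient bound, this gives
$$ \Big(\sup_{B_{1/2}}w\Big)^{n+1}\le C\,F(3/4)\le C'\,2^{-\frac1{4\lambda}},$$
with~$C$ and~$C'$ depending only on~$n$. For small~$\lambda$ we deduce that~$w\le\lambda/2$ in~$B_{1/2}$. Rescaling and iterating, we find~$w(0)=0$. This proves~\eqref{ND}.\smallskip

\emph{Step 2: the limit is flat.} Up to a subsequence, $w_k$ converges locally uniformly to a function~$w_\infty$ which is homogeneous of degree one, and nonzero by~\eqref{ND}. Since~$w_k^{s_k}\to1$ locally uniformly in~$\{w_\infty>0\}$, we have~$\cE_0(w_\infty,B_R)\le\liminf_k\cE_{s_k}(w_k,B_R)$.

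Let~$v\in H^1_{\rm loc}(\R^n)$ be nonnegative and agree with~$w_\infty$ outside~$B_R$. By truncation, we may assume that it is bounded in~$B_R$. Given~$\sigma\in(0,1)$, take a cutoff function~$\zeta$ equal to~$1$ in~$B_R$ and supported in~$B_{R+\sigma}$, and compare~$w_k$ with~$v+(1-\zeta)(w_k-w_\infty)$. For large~$k$, the gradient of this function is bounded by~$2$ in~$B_{R+\sigma}\setminus B_R$, and so
$$ \cE_{s_k}(w_k,B_R)\le\cE_{s_k}(v,B_R)+C_R\,\sigma.$$
Sending~$k\to+\infty$ and then~$\sigma\searrow0$, we see that~$w_\infty$ is a global minimizer of~$\cE_0$. By~[B], it is flat.

Let~$\e_k$ be the least number such that, for some unit vector~$e$,
\begin{equation}\label{FLAT}
(x\cdot e-\e_k)_+\le w_k\le(x\cdot e+\e_k)_+\qquad\mbox{in }\overline{B_1}.
\end{equation}
Then~$\e_k>0$ because~$w_k$ is not flat, and~$\e_k\to0$ by the uniform convergence and~\eqref{ND}. After rotating each~$w_k$, we can suppose that~$e=e_n$.\smallskip

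\emph{Step 3: linearization.} Following the approach of~\cite{D}, we consider~$v_k:=(w_k-x_n)/\e_k$ in~$\overline{\Omega_k}$. These functions are homogeneous of degree one, and
$$ |v_k|\le|x|,\qquad\partial_nv_k\le0,\qquad\Delta v_k+\frac{s_k\,(\nabla w_k+e_n)}{2w_k}\cdot\nabla v_k=0\qquad\mbox{in }\Omega_k.$$
So a subsequence converges locally uniformly in~$\{x_n>0\}$ to a harmonic function which is nonincreasing in~$x_n$. For~$x_n\ge0$, let~$v^*(x)$ be the upper limit of~$v_k(y)$ as~$k\to+\infty$ and~$\overline{\Omega_k}\ni y\to x$, and extend~$v^*$ evenly in~$x_n$. This function is upper semicontinuous and locally bounded. Integrating by parts in~$\{|x_n|>\sigma\}$, using the monotonicity in~$x_n$ and sending~$\sigma\searrow0$, we find that~$\Delta v^*\le0$ in the sense of distributions.

We claim that~$v^*$ is also subharmonic in~$\R^n\setminus\{0\}$. If not, there are a point~$x_0\ne0$ of~$\{x_n=0\}$ and a smooth function~$\phi$ such that~$v^*-\phi$ has a strict local maximum at~$x_0$ and~$\Delta\phi<0$ near~$x_0$. By symmetrization, we can take~$\phi$ even in~$x_n$. Fix a small~$\sigma>0$ and set
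$$ \Phi_k:=x_n+\e_k(\phi-\sigma x_n).$$
For infinitely many~$k$, the function~$w_k-\Phi_k$ has a local maximum relative to~$\overline{\Omega_k}$ at a point~$y_k$ close to~$x_0$. This point is not in~$\Omega_k$, since there~$\Delta w_k\ge0>\Delta\Phi_k$. Hence~$y_k\in\partial\Omega_k$, and~[R] gives~$|\nabla\Phi_k(y_k)|\ge1$. But the last coordinate of~$y_k$ is~$O(\e_k)$, so that~$\partial_n\phi(y_k)=O(\e_k)$ and
$$ |\nabla\Phi_k(y_k)|^2=1-2\sigma\e_k+O(\e_k^2)<1$$
for large~$k$. This contradiction proves the claim.

Thus~$v^*$ is harmonic in~$\R^n\setminus\{0\}$. Being homogeneous of degree one and even in~$x_n$, it has the form~$v^*(x)=\bar e\cdot x$, with~$\bar e\perp e_n$. By the definition of~$v^*$,
$$ w_k\le x_n+\e_k\,\bar e\cdot x+o(\e_k)\qquad\mbox{uniformly in }\overline{\Omega_k}\cap\overline{B_1}.$$
On the other hand, by the gradient bound and the interior convergence,
$$ w_k(x)\ge w_k(x+2e_n)-2=x_n+\e_k\,\bar e\cdot x+o(\e_k)\qquad\mbox{uniformly in }\overline{B_1}.$$
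Since~$|e_n+\e_k\bar e|=1+O(\e_k^2)$, we obtain~\eqref{FLAT} for a new direction, with~$o(\e_k)$ in place of~$\e_k$. This contradicts the minimality of~$\e_k$.
\end{proof}

\section{Proof of Theorems~\ref{TH1} and~\ref{TH2}}\label{PRO}

Let~$\gamma\in(0,2/5]$, so that~$s\in(0,1/2]$. Let~$w$ be given by Proposition~\ref{EXI} and Lemma~\ref{LRED}, and set~$u:=(\sqrt2\,w/a)^a$. This function is homogeneous of degree~$a$, it depends only on~$|x'|$ and~$|z|$, and it is positive exactly in~$\{|z|<t_0|x'|\}$, with~$t_0\in(0,1]$.

By~\eqref{GRAD}, \eqref{ANG} and Proposition~\ref{EXI}, both~$\nabla w$ and~$\nabla\log\varphi_{3.22}$ are locally Lipschitz in~$\overline\Omega\setminus\{0\}$. Hence, in view of Propositions~\ref{SUPER} and~\ref{EIK}, Lemma~\ref{BELOW} shows that~$u$ is minimizing from below. It is minimizing from above by Proposition~\ref{ABOVE}. Thus it is a global minimizer, by Lemma~\ref{SIDES}, and Theorem~\ref{TH1} is proved.

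The positivity set of this cone is not a halfspace, so~$d^*(\gamma)\le7$ for~$\gamma\in(0,2/5]$. For~$\gamma\in[2/5,1)$ the radial cone is minimizing in~$\R^7$, by~\eqref{RAD} (see also Section~\ref{COM}). This gives part~[i] of Theorem~\ref{TH2}. Part~[ii] follows from part~[i] and Proposition~\ref{LOW}.\qed

\section{A comment about the radial cone}\label{COM}

The case of~\eqref{RAD} used above is due to~\cite{CT2}, with minimality from above already in~\cite{SY}. We note that it also follows quickly from Section~\ref{CAL}.

Let~$n=7$ and~$\gamma\in[2/5,1)$, so that~$s\ge1/2$. The radial cone corresponds to~$w=q|x|$, with~$q^2=s/(s+12)$. The function~$\varphi:=|x|^{1-1/q}$ satisfies~$|\nabla w-w\nabla\log\varphi|=1$ and
$$ \frac{q^2|x|^2L\varphi}\varphi=1+s-(7+s)\,q.$$
This is nonpositive, because~$(1+s)^2(s+12)-s(7+s)^2=12(1-2s)\le0$. So~$u$ is minimizing from below, by Lemma~\ref{BELOW}.

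If~$u+\zeta$ is a competitor with~$\zeta\ge0$, then
$$ (u+\zeta)^\gamma\ge u^\gamma+\gamma u^{\gamma-1}\zeta-\frac{\gamma(1-\gamma)}2\,u^{\gamma-2}\zeta^2,\qquad\mbox{and}\qquad \gamma(1-\gamma)u^{\gamma-2}=\frac{(2-a)(5+a)}{|x|^2}\le\frac6{|x|^2}.$$
Using the equation for~$u$, we find
$$ J_\gamma(u+\zeta,B_R)-J_\gamma(u,B_R)\ge\frac12\int_{B_R}\Big(|\nabla\zeta|^2-\frac{6\,\zeta^2}{|x|^2}\Big)\ge0,$$
since the Hardy constant in~$\R^7$ is~$25/4$. Hence~$u$ is also minimizing from above, and Lemma~\ref{SIDES} applies.

\end{document}
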